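\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\W}{\mathbf{W}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}

\title{Solvable groups of type $\F_n$ with large Fitting length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
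For every $n$ and every finite solvable group $B$, we construct a residually finite solvable group of type $\F_n$ all of whose subgroups of finite index contain $B$. Thus no finiteness property $\F_n$ bounds the Fitting length of a solvable group, even virtually, although solvable groups of type $\F_\infty$ are virtually nilpotent-by-abelian. Already in derived length three there are groups of type $\F_n$ that are not virtually metanilpotent. We also show that the finitely generated free groups of the product variety $\mathrm{var}(B)\,\mathfrak{A}$ embed in solvable groups of type $\F_n$.
\end{abstract}
\maketitle

\section{Introduction}

A group is of \emph{type $\F_n$} if it has a classifying space with finite $n$-skeleton. Type $\F_1$ is finite generation, type $\F_2$ is finite presentability, and type $\F_n$ implies its homological counterpart $\FP_n$. For solvable groups the two ends of this scale look very different. A finitely generated solvable group can have any \emph{Fitting length} (the least length of a normal series with nilpotent factors), even after passing to subgroups of finite index. A solvable group of type $\FP_\infty$ is virtually torsion-free of finite rank by a theorem of Kropholler \cite{Kr}, and so it is virtually nilpotent-by-abelian.

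The problem addressed here is whether this collapse takes place at a finite stage. Is there an $n$ such that every solvable group of type $\F_n$ is virtually nilpotent-by-abelian, or at least virtually of bounded Fitting length?

The known results point towards a positive answer. Solvable linear groups, which supply the standard examples of type $\F_n$, are virtually nilpotent-by-abelian. Robinson and Strebel \cite{RS} found finitely presented solvable groups that are not, but these are still metanilpotent. Indeed, an abelian-by-polycyclic group is virtually metanilpotent if it is finitely presented \cite{BRW}, and virtually nilpotent-by-abelian if it is of type $\FP_3$ \cite{GKR}. We know of no published example of a finitely presented solvable group that is not virtually metanilpotent.

\subsection{The Fitting length}

We show that the answer is negative for every $n$.

\begin{thmA}\label{thm:A}
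Let $n\geq 2$ and let $B$ be a finite solvable group. There is a residually finite solvable group of type $\F_n$ in which every subgroup of finite index contains a copy of $B$. In particular, for all $n$ and $h$ there is a solvable group of type $\F_n$ all of whose subgroups of finite index have Fitting length at least $h$.
\end{thmA}

The first new examples occur in the smallest possible derived length.

\begin{thmA}\label{thm:B}
For every $n\geq 2$ there is a solvable group of derived length three and of type $\F_n$ that is not virtually metanilpotent.
\end{thmA}

\begin{remark}
By Kropholler's theorem, neither statement holds for $n=\infty$.
\end{remark}

\subsection{An embedding theorem}

Baumslag \cite{Ba} and Remeslennikov \cite{Re} proved that every finitely generated metabelian group embeds in a finitely presented one. Thomson \cite{Th} did the same for solvable linear groups. In the metabelian case, type $\FP_n$ was reached by Groves and Kochloukova \cite{GK} for $n\leq 4$ and by Kochloukova and da Silva \cite{KS} for all $n$. All the groups in these theorems are virtually nilpotent-by-abelian. The next result goes beyond that class.

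\begin{thmA}\label{thm:C}
Let $B$ be a finite solvable group, let $\Phi$ be a free group of finite rank, and let $V$ be the intersection of the kernels of all homomorphisms $[\Phi,\Phi]\to B$. For every $n\geq 2$, the group $\Phi/V$ embeds in a residually finite solvable group of type $\F_n$.
\end{thmA}

The groups $\Phi/V$ are the finitely generated free groups of the variety $\mathrm{var}(B)\,\mathfrak{A}$, where $\mathfrak{A}$ is the variety of abelian groups. We do not obtain an embedding theorem for arbitrary recursively presented solvable groups.

\subsection{The construction}

Our groups are explicit. Let $R$ be the ring of regular functions on the complement of finitely many points in the projective line over a finite field of characteristic $p$, and let $Q$ be a free abelian group of units of $R$. Let $K$ be a finite group with an automorphism $\alpha$ satisfying $\alpha^p=1$. The groups in Theorems \ref{thm:A} and \ref{thm:B} have the form
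\[
(L\rtimes A_d)\rtimes Q.
\]
Here $L$ consists of the continuous maps from the Cantor set $\Hom(R,\FF_p)$ to $K$, and $A_d$ consists of the polynomial functions of degree at most $d$ on that set. A function $f$ acts on the value at a point $x$ by $\alpha^{f(x)}$.

In \S\ref{sec:functors} we use the valuations at the missing points to reduce type $\F_n$ to the connectivity of certain finite coset posets. In \S\ref{sec:lamps} we prove this connectivity, provided that $\alpha$ fixes no homology class of $K$ of small positive degree. Two properties of polynomials are responsible. They recover a small set of points from its moments, and they can be modified independently on parallel hyperplanes at a bounded cost in degree. In \S\ref{sec:groups} we construct the groups $K$ and deduce the theorems.

\subsection*{Conventions}
We fix $n\geq 2$. The letter $p$ denotes a prime, and $k=\FF_p$. Vector spaces and tensor products are over $k$ unless stated otherwise. A poset is identified with its geometric realization. The term $(-1)$-connected means nonempty, and a map is trivial on $\pi_0$ if its image lies in one component. We write $\gamma_j$ for the terms of the lower central series.

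\section{From functors to groups of type $\F_n$}\label{sec:functors}

By a \emph{group functor} we mean a functor $\G$ from vector spaces to groups that commutes with filtered colimits. Injective linear maps split, so we may regard $\G(W')$ as a subgroup of $\G(W)$ whenever $W'\subseteq W$.

\subsection{Coset posets}

A \emph{decomposition} $\W$ is a finite-dimensional vector space $W=W_0\oplus W_1\oplus\dots\oplus W_r$, where $r\geq0$ is arbitrary and summands may be zero. For $\sigma\subseteq[r]=\{1,\dots,r\}$ put
\[
W_\sigma=W_0\oplus\bigoplus_{i\in\sigma}W_i,\qquad G=\G(W),\qquad G_\sigma=\G(W_\sigma).
\]
Let $\PP_c$ be the poset of subsets of $[r]$ with at most $c$ elements. Let $X_c=X_c(\G,\W)$ be the set of pairs $(\sigma,gG_\sigma)$ with $\sigma\in\PP_c$ and $g\in G$, ordered by inclusion in both entries. It is the homotopy colimit of the sets $G/G_\sigma$ over $\PP_c$. Posets of this kind were studied by Abels and Holz \cite{AH}.

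\begin{definition}
The group functor $\G$ is \emph{$m$-stable} if there is a \emph{threshold} $c_0$ such that $X_c(\G,\W)$ is $m$-connected for all $c\geq c_0$ and all decompositions $\W$.
\end{definition}

By passing to filtered colimits, the same conclusion then holds when the $W_i$ have infinite dimension.

\begin{lemma}\label{lem:essential}
Suppose that for every $c$ there is $c'\geq c$ such that, for all $\W$, the inclusion $X_c\to X_{c'}$ is trivial on $\pi_j$ for $j\leq m$. Then $\G$ is $m$-stable.
\end{lemma}
\begin{proof}
The case $m=-1$ is clear, so by induction $\G$ is $(m-1)$-stable, say with threshold $c_0$. The poset $X_{c+1}$ is obtained from $X_c$ by adding maximal elements $(\sigma,gG_\sigma)$ with $|\sigma|=c+1$. The elements below such an element form a copy of the poset $X_c$ for the decomposition of $W_\sigma$, and this is $(m-1)$-connected if $c\geq c_0$. Hence $X_{c_0}\to X_c$ is surjective on $\pi_m$ for all $c\geq c_0$. By hypothesis it is also trivial on $\pi_m$ once $c$ exceeds a bound independent of $\W$.
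\end{proof}

For a vector space $W$, let $S(W)$ be the profinite set $\Hom(W,k)$. We regard elements of $W$ as functions on $S(W)$. Let $A_d(W)$ be the additive group of functions spanned by the products of at most $d$ elements of $W$, including the constants.

Given a decomposition, we always choose a basis of $W$ that is a union of bases of the $W_i$, and we call its elements \emph{coordinates}. The \emph{monomials} in the coordinates of degree at most $d$, with all exponents less than $p$, form a basis of $A_d(W)$. Each of them lies in $A_d(W_\sigma)$ for some $\sigma$ with $|\sigma|\leq d$.

\begin{lemma}\label{lem:poly}
Let $d\geq1$, and let $\G$ be $A_d$ or $A_d/A_{d'}$ with $d'<d$. Then $X_c(\G,\W)$ is $m$-connected for $c\geq d(m+1)$.
\end{lemma}
\begin{proof}
Let $Y$ be the product of copies of a one-vertex $K(\Z/p,1)$, one for each monomial in the basis of $G$. Let $Y_\sigma$ be the subproduct corresponding to $G_\sigma$. The preimage of $Y_\sigma$ in the universal cover $\widetilde Y$ has contractible components, indexed by $G/G_\sigma$. Since $Y_\sigma\cap Y_\tau=Y_{\sigma\cap\tau}$, the union of these preimages over $\sigma\in\PP_c$ is their homotopy colimit, so it is homotopy equivalent to $X_c$. A $j$-cell of $Y$ involves at most $j$ factors, and hence lies in some $Y_\sigma$ with $|\sigma|\leq dj$. The union therefore contains the $(m+1)$-skeleton of the contractible complex $\widetilde Y$.
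\end{proof}

\subsection{Extensions}

The following lemma will let us gain one degree of connectivity by enlarging a functor.

\begin{lemma}\label{lem:extension}
Let $m\geq2$, and let $\N$ be a normal subgroup functor of $\G$. Assume that $\N$ is $(m-1)$-stable and that $\G/\N$ is $m$-stable. Assume also that for every $b$ there is $b'\geq b$ such that the natural map $X_b(\N,\W)\to X_{b'}(\G,\W)$ is zero on $H_m$ for all $\W$. Then $\G$ is $m$-stable.
\end{lemma}
\begin{proof}
Given $c$, choose $b\geq c$ above the thresholds of $\N$ and $\G/\N$. Let $Z$ be the poset of triples
\[
(\sigma,\ \tau,\ gG_\sigma N_{\sigma\cup\tau}),\qquad \sigma,\tau\in\PP_b,\quad g\in G,
\]
ordered by inclusion in each entry. The inclusion $X_c(\G,\W)\to X_{2b}(\G,\W)$ factors through $Z$. The first map sends $(\sigma,gG_\sigma)$ to $(\sigma,\sigma,gG_\sigma)$, and the second sends the displayed triple to $(\sigma\cup\tau,gG_{\sigma\cup\tau})$.

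Forgetting $\tau$ and dividing by $N=\N(W)$ gives a map from $Z$ to the $m$-connected poset $Y=X_b(\G/\N,\W)$. It exhibits $Z$ as the Grothendieck construction of its fibres $Z_y$, so $Z$ is their homotopy colimit \cite{Tho}. Let $\W^\sigma$ be the decomposition obtained by replacing $W_0$ with $W_\sigma$, and $W_i$ with $0$ for $i\in\sigma$. If $y=(\sigma,gG_\sigma N)$, then left multiplication by $g$ identifies $X_b(\N,\W^\sigma)$ with $Z_y$, because $N\cap G_\sigma=N_\sigma$. So the fibres are $(m-1)$-connected. It follows that $Z$ is $(m-1)$-connected and that $H_m(Z)$ is generated by the images of the groups $H_m(Z_y)$. In particular $\G$ is $(m-1)$-stable, by Lemma \ref{lem:essential}.

Up to translation by $g$, the map $Z_y\to X_{b+b'}(\G,\W)$ is the composite
\[
X_b(\N,\W^\sigma)\to X_{b'}(\G,\W^\sigma)\to X_{b+b'}(\G,\W),
\]
where the second arrow replaces $\tau$ with $\sigma\cup\tau$. This is zero on $H_m$. Hence $Z\to X_{c'}(\G,\W)$ is zero on $H_m$ for $c'\geq b+b'$. For large $c'$ the target is $(m-1)$-connected, so the map is trivial on $\pi_m$ by the Hurewicz theorem. Now apply Lemma \ref{lem:essential} again.
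\end{proof}

\subsection{Divisors on the projective line}\label{sec:divisors}

Let $r\geq2$. Choose a finite field $E\supseteq k$ with distinct elements $a_1=0,a_2,\dots,a_{r-1}$, and put $a_r=\infty$. Define
\[
R=E\bigl[t,(t-a_1)^{-1},\dots,(t-a_{r-1})^{-1}\bigr],\qquad Q=\langle t-a_1,\dots,t-a_{r-1}\rangle\leq R^\times.
\]
The group $Q\cong\Z^{r-1}$ acts on the vector space $R$ by multiplication.

\begin{theorem}\label{thm:functor}
Let $\G$ be $(n-1)$-stable with threshold less than $r$, and suppose that $\G(W)$ is of type $\F_n$ for all finite-dimensional $W$. Then $\G(U\otimes R^{\otimes s})\rtimes Q^s$ is of type $\F_n$ for all finite-dimensional $U$ and all $s\geq 1$.
\end{theorem}
\begin{proof}
We first treat $\Gamma=\G(R)\rtimes Q$. For $D\in\Z^r$ with $\deg D=\sum_iD_i\geq0$, let
\[
R_D=\{f\in R : \operatorname{ord}_{a_i}f\geq-D_i\text{ for all }i\},
\]
a space of dimension $\deg D+1$ over $E$. Let $Y$ be the poset of pairs $(D,g\G(R_D))$ with $\deg D\geq0$ and $g\in\G(R)$, ordered by the coordinatewise order on $D$ and by inclusion of cosets. It is directed, hence contractible. We have $qR_D=R_{D-\operatorname{div}q}$ for $q\in Q$, and $\operatorname{div}$ identifies $Q$ with the group of vectors of degree zero. So $\Gamma$ acts on $Y$, and the stabilizer of a chain is conjugate to $\G(R_D)$, where $D$ belongs to the least element of the chain. The subposet $Y_e$ defined by $\deg D\leq e$ has finitely many orbits of chains.

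The poset $Y_{e+1}$ is obtained from $Y_e$ by adding maximal elements $y=(D,g\G(R_D))$. Suppose that $e\geq r$, and put $D^-=D-(1,\dots,1)$. The operation $D'\mapsto\max(D',D^-)$ deformation retracts $Y_{<y}$ onto the subposet where $D^-\leq D'<D$. Put $W_0=R_{D^-}$, and let $W_i$ be an $E$-line complementary to $W_0$ in $R_{D^-+e_i}$, where $e_i$ is the $i$th unit vector. Comparing pole orders and dimensions gives
\[
R_{D^-+\sum_{i\in\sigma}e_i}=W_0\oplus\bigoplus_{i\in\sigma}W_i .
\]
Thus $Y_{<y}\simeq X_{r-1}(\G,\W)$, which is $(n-1)$-connected. The pair $(Y,Y_r)$ is therefore $n$-connected, and $Y_r$ is $(n-1)$-connected. A group that acts cocompactly on an $(n-1)$-connected complex, with cell stabilizers of type $\F_n$, is of type $\F_n$ \cite{Br}. Hence $\Gamma$ is of type $\F_n$.

Applying this to the functor $\G(U\otimes-)$ shows that $\G'(U)=\G(U\otimes R)\rtimes Q$ is of type $\F_n$ for all finite-dimensional $U$. Moreover $X_c(\G',\W)=X_c(\G,\W\otimes R)$, so $\G'$ is $(n-1)$-stable with the same threshold. The theorem follows by induction on $s$.
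\end{proof}

\begin{remark}
For $\G(W)=W$ the group $\Gamma$ is metabelian, and its finiteness properties are due to Kochloukova \cite{Ko} and Bux \cite{Bux}, following \AA berg \cite{Ab}. The poset $Y_r$ plays the role of their subspace of a product of trees. Induction on tensor factors is used in the same way in \cite{GK}.
\end{remark}

\section{Direct powers twisted by polynomials}\label{sec:lamps}

We now construct stable functors whose values have large Fitting length.

\subsection{The functor}

\begin{definition}
Let $K$ be a finite group of order prime to $p$, and let $\alpha$ be an automorphism of $K$ with $\alpha^p=1$. The pair $(K,\alpha)$ is \emph{admissible} if $\alpha$ fixes no nonzero vector of $H_j(K;\FF_\ell)$, for all primes $\ell$ and all $1\leq j\leq n$.
\end{definition}

Fix an admissible pair. Let $L(W)$ be the group of continuous maps $S(W)\to K$. A function $f\in A_d(W)$ acts on it by
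\[
(f\cdot g)(x)=\alpha^{f(x)}\bigl(g(x)\bigr).
\]
This defines a group functor $\G_d=L\rtimes A_d$, which takes finite values on finite-dimensional spaces.

\begin{theorem}\label{thm:stable}
For $1\leq m\leq n-1$ and $d=2n+m(p-1)$, the functor $\G_d$ is $m$-stable.
\end{theorem}

The proof occupies the rest of this section. Given a decomposition, we abbreviate $S=S(W)$, $S_\sigma=S(W_\sigma)$, $L=K^S$ and $L_\sigma=K^{S_\sigma}$. For $x\in S$ we write $x_\sigma$ for its image in $S_\sigma$. We let $L^x$ be the kernel of evaluation at $x$, so that
\[
L^x_\sigma:=L^x\cap L_\sigma=K^{S_\sigma\smallsetminus\{x_\sigma\}}.
\]

\subsection{A vanishing lemma for cubes}

For a functor $M$ from a poset $P$ to vector spaces, $H_a(P;M)$ denotes the $a$th derived functor of the colimit.

\begin{lemma}\label{lem:cube}
Let $M$ be a functor from the subsets of $[r]$ to vector spaces over a field, and let $d\geq1$. Suppose there is a monotone function $h$ from the subsets of $[r]$ to $\{1,\dots,n+2\}$ with the following properties, for all $\sigma\subseteq\tau$.
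\begin{enumerate}
\item If $h(\sigma)=h(\tau)$, then $M(\sigma)\to M(\tau)$ is an isomorphism.
\item If $h(\sigma)<h(\tau)$, then $h(\sigma)<h(\sigma')$ for some $\sigma\subseteq\sigma'\subseteq\tau$ with $|\sigma'\smallsetminus\sigma|\leq d$.
\end{enumerate}
Then for $c\geq2d(n+1)$ we have $H_0(\PP_c;M)=M([r])$ and $H_a(\PP_c;M)=0$ for $1\leq a\leq n$.
\end{lemma}
\begin{proof}
Let $C(\sigma,\tau)$ be the total complex of the cube of spaces $M(\rho)$ with $\sigma\subseteq\rho\subseteq\tau$, where $M(\rho)$ is placed in degree $|\tau\smallsetminus\rho|$. We claim that
\begin{equation}\label{eq:cube}
H_aC(\sigma,\tau)=0\quad\text{whenever}\quad|\tau\smallsetminus\sigma|>d\,\bigl(a+h(\tau)-h(\sigma)\bigr).
\end{equation}
We use induction on $|\tau\smallsetminus\sigma|$, and we may assume $a\geq0$. If $h(\sigma)=h(\tau)$, then the cube has positive dimension and all its maps are isomorphisms, so its total complex is acyclic.

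Otherwise choose $\sigma'$ as in (2), and put $\beta=\sigma'\smallsetminus\sigma$. Filtering by $|\rho\cap\beta|$ gives subquotients that are direct sums of the complexes
\[
C\bigl(\sigma\cup(\beta\smallsetminus\delta),\ \tau\smallsetminus\delta\bigr),\qquad\delta\subseteq\beta,
\]
shifted up by $|\delta|$. The dimension of the cube has dropped by $|\beta|\leq d$. If $\delta$ is empty, then the difference between the values of $h$ has dropped by at least one. If not, then that difference has not increased, and the relevant degree $a-|\delta|$ has dropped by at least one. In both cases the inductive hypothesis applies. This proves \eqref{eq:cube}.

The relative group $H_a(\PP_{c+1},\PP_c;M)$ is the direct sum of the groups $H_aC(\emptyset,\tau)$ with $|\tau|=c+1$. By \eqref{eq:cube} it vanishes for $a\leq n+1$ and $c\geq2d(n+1)$. So $H_a(\PP_c;M)=H_a(\PP_r;M)$ for $a\leq n$, and $\PP_r$ has greatest element $[r]$.
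\end{proof}

\subsection{Coinvariants}

The next result is where we use that a small set of points is determined by its moments.

\begin{proposition}\label{prop:coinvariants}
Let $d\geq2n$, $c\geq2d(n+1)$ and $1\leq m\leq n-1$. If $X=X_c(\G_d,\W)$ is $(m-1)$-connected, then the coinvariants $H_m(X)_{L^x}$ vanish for every $x\in S$.
\end{proposition}
\begin{proof}
The poset $X$ is finite. So it suffices to prove the statement with coefficients in $\kappa=\overline{\FF}_\ell$ for each prime $\ell$, and all homology below has these coefficients. Let $X_h$ be the homotopy orbit space of $L^x$ on $X$. There is an exact sequence
\[
H_{m+1}(X_h)\to H_{m+1}(L^x)\to H_m(X)_{L^x}\to H_m(X_h)\to H_m(L^x).
\]
We will show that $H_j(X_h)\to H_j(L^x)$ is an isomorphism for $j\leq n$.

Write $A=A_d(W)$ and $A_\sigma=A_d(W_\sigma)$. The group $L$ is the product of $L^x$ and the constant maps, so $G/G_\sigma=(L^x\rtimes A)/(L^x_\sigma\rtimes A_\sigma)$. The spectral sequence of a homotopy colimit therefore reads
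\[
E^2_{a,j}=H_a\bigl(\PP_c;\ \sigma\mapsto\kappa A\otimes_{\kappa A_\sigma}H_j(L^x_\sigma)\bigr)\ \Longrightarrow\ H_{a+j}(X_h).
\]
It is enough to show that, for $j\leq n$,
\begin{equation}\label{eq:E2}
E^2_{0,j}=H_j(L^x)\qquad\text{and}\qquad E^2_{a,j}=0\quad\text{for }1\leq a\leq n.
\end{equation}
For $j=0$ this follows from Lemma \ref{lem:poly}. For $j>0$ and $\ell=p$ all these groups vanish, since $p\nmid|K|$. So assume that $1\leq j\leq n$ and $\ell\neq p$, and fix a primitive $p$th root of unity $\zeta\in\kappa$.

The coefficient functor splits according to the characters $\zeta^\theta$ of $A$, where $\theta\in\Hom(A,k)$. Fix $\theta$. The corresponding summand $M$ assigns to $\sigma$ the subspace of $H_j(L^x_\sigma)$ on which $A_\sigma$ acts by $\zeta^\theta$. The map $M(\sigma)\to M(\tau)$ is induced by inclusion, followed by projection to the eigenspace. We will apply Lemma \ref{lem:cube} to $M$.

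Say that $\theta$ is \emph{represented at $\sigma$} if there is a function $\nu_\sigma\colon S_\sigma\to k$, supported on at most $n$ points, such that
\[
\theta(f)=\sum_{y\in S_\sigma}\nu_\sigma(y)f(y)\qquad\text{for all }f\in A_\sigma.
\]
Such a function is unique. Indeed, among any $2n$ points, a given one is separated from the rest by a product of at most $2n-1$ affine functions. If $\theta$ is represented at $\tau$, then it is represented at each $\sigma\subseteq\tau$, by the sum of $\nu_\tau$ over the fibres of $S_\tau\to S_\sigma$. When $\theta$ is represented at $\sigma$, put
\[
T_\sigma=\supp\nu_\sigma\cup\{x_\sigma\},\qquad h(\sigma)=|T_\sigma|.
\]
Otherwise put $h(\sigma)=n+2$. If $\sigma\subseteq\tau$ and $\theta$ is represented at $\tau$, then $T_\sigma$ lies in the image of $T_\tau$. So $h$ is monotone. Moreover, if $h(\sigma)=h(\tau)\leq n+1$, then $T_\tau$ maps bijectively onto $T_\sigma$, carrying $\nu_\tau$ to $\nu_\sigma$.

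To check condition (1), use the K\"unneth formula
\[
H_j(L^x_\sigma)=\bigoplus_{\sum j_y=j}\ \bigotimes_{y\in S_\sigma\smallsetminus\{x_\sigma\}}H_{j_y}(K),
\]
and split each tensor factor into eigenspaces of $\alpha$, with eigenvalues $\zeta^{\nu(y)}$. By admissibility, $\nu(y)\neq0$ exactly when $j_y>0$. So each $\nu$ that occurs is supported on at most $n$ points, and $f\in A_\sigma$ acts on the corresponding summand by $\zeta^{\sum_y\nu(y)f(y)}$. Thus $M(\sigma)=0$ unless $\theta$ is represented at $\sigma$ and $\nu_\sigma(x_\sigma)=0$. In the remaining case, restriction to $\supp\nu_\sigma$ identifies $M(\sigma)$ with the summand of $H_j(K^{\supp\nu_\sigma})$ indexed by $\nu_\sigma$. If $h(\sigma)=h(\tau)$, then either both spaces vanish, or these identifications are compatible with the bijection $\supp\nu_\tau\to\supp\nu_\sigma$. This proves (1).

For condition (2), suppose that $h(\sigma')=h(\sigma)\leq n+1$ for all $\sigma\subseteq\sigma'\subseteq\tau$ with $|\sigma'\smallsetminus\sigma|\leq d$. Each $y\in T_\sigma$ has a unique lift to $T_{\sigma\cup\{i\}}$ for each $i\in\tau\smallsetminus\sigma$. Together these lifts define a point $\tilde y\in S_\tau$, and the point obtained from $x_\sigma$ is $x_\tau$. For $\sigma'$ as above, the lift of $y$ to $T_{\sigma'}$ must be the image of $\tilde y$. Hence
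\[
\theta(f)=\sum_{y\in T_\sigma}\nu_\sigma(y)f(\tilde y)
\]
for all $f\in A_{\sigma'}$. These subspaces span $A_\tau$, because each monomial lies in one of them. So $\theta$ is represented at $\tau$ and $h(\tau)=h(\sigma)$. This proves (2), and \eqref{eq:E2} follows from Lemma \ref{lem:cube}.
\end{proof}

\subsection{Generators and relations}

The commutator argument in the next proof is a standard one for subdirect products; see \cite{BHMS}.

\begin{lemma}\label{lem:generation}
The group $L$ is generated by the $A_1(W)$-conjugates of the subgroups $L_\sigma$ with $|\sigma|\leq1$.
\end{lemma}
\begin{proof}
We may assume $W\neq0$. Let $H$ be the subgroup generated by these conjugates. Two distinct points of $S$ have distinct images in some $S_\sigma$ with $|\sigma|\leq1$. So for $x\neq y$ there is an element of $H$ with any prescribed value at $x$ and with value $1$ at $y$. An iterated commutator of such elements, one for each $y\neq x$, is supported at $x$. Hence $H$ contains $\gamma_{|S|-1}(L)$, and it suffices to show that $H$ maps onto $L^{\mathrm{ab}}=(K^{\mathrm{ab}})^S$.

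By admissibility $\alpha-1$ is invertible on $K^{\mathrm{ab}}$. Since $\alpha^{e-e'}$ generates the same group as $\alpha$, the map $\alpha^e-\alpha^{e'}$ is also invertible for $e\neq e'$ in $k$. Write $\alpha^f$ for the action of $f\in A_1(W)$ on $L^{\mathrm{ab}}$. The operator
\[
\prod_{u}\ \prod_{e\neq u(x)}(\alpha^u-\alpha^e),
\]
where $u$ runs over the coordinates, is invertible on the factor at $x$ and zero on all the other factors. It preserves the image of $H$, which contains the constant maps. So that image contains the factor at $x$, for every $x$.
\end{proof}

\begin{proposition}\label{prop:simply}
Let $d\geq2n$ and $d'=d+p-1$. Then $\G_{d'}$ is $1$-stable.
\end{proposition}
\begin{proof}
Let $c\geq2d'(n+1)$, $G=\G_{d'}(W)$ and $X=X_c(\G_{d'},\W)$. We may assume $W\neq0$. Let $\widetilde G$ be the colimit of the groups $G_\sigma$ over $\sigma\in\PP_c$; it is the fundamental group of the homotopy orbit space of $G$ on $X$. The map $\widetilde G\to G$ is surjective by Lemma \ref{lem:generation}. So $X$ is connected, and $\Pi=\pi_1(X)$ is the kernel of this map.

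Since $G_\sigma\cap G_\tau=G_{\sigma\cap\tau}$, we may regard the union of these $G_\sigma$ as a subset of $\widetilde G$. Any two monomials lie in a common $G_\sigma$, so the monomials generate a copy of $A_{d'}=A_{d'}(W)$ in $\widetilde G$. We continue to write $f\cdot g$ for conjugation by $f\in A_{d'}$, and we let $A_d\leq A_{d'}$ be the evident subgroup.

Let $\Lambda\leq\widetilde G$ be generated by the $A_d$-conjugates of the $L_\sigma$ with $|\sigma|\leq1$. By Lemma \ref{lem:generation}, applied to $W_\sigma$, it contains $L_\sigma$ for every $\sigma\in\PP_c$. If $f'\in A_{d'}$ is a monomial and $g\in L_\sigma$ with $|\sigma|\leq1$, then $f'\cdot g$ lies in some $L_\tau$ with $|\tau|\leq d'+1$. As $A_{d'}$ is abelian, it follows that $A_{d'}$ normalizes $\Lambda$. Hence $\widetilde G=\Lambda\rtimes A_{d'}$ and $\Pi=\ker(\Lambda\to L)$.

For a coordinate $u$ and $e\in k$, let $\Lambda_{u,e}$ be generated by the $A_d$-conjugates of those elements of the groups $L_\sigma$, $|\sigma|\leq d$, that are supported on the hyperplane $\{u=e\}$. For fixed $u$ these subgroups generate $\Lambda$. We claim that they commute with each other. The indicator function of the hyperplane is
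\[
\delta_e=1-(u-e)^{p-1},
\]
and $\delta_eA_d\subseteq A_{d'}$. Let $g\in L_\sigma$ and $g'\in L_{\sigma'}$ be supported on $\{u=e\}$ and $\{u=e'\}$, where $|\sigma|,|\sigma'|\leq d$ and $e\neq e'$. For $f\in A_d$ and $e''\neq e$, the element $\delta_{e''}f$ commutes with $g$ in $\widetilde G$. Indeed, it suffices to check this when $f$ is a monomial, and then both lie in some $G_\tau$ with $|\tau|\leq2d+1$. The same applies to $g'$. So for $f,f'\in A_d$, the elements $f\cdot g$ and $f'\cdot g'$ are the conjugates of $g$ and $g'$ by the single element $\delta_ef+\delta_{e'}f'$. Since $g$ and $g'$ commute in $L_{\sigma\cup\sigma'}$, the claim follows. In particular each $\Lambda_{u,e}$ is normal in $\Lambda$.

For $x\in S$ define normal subgroups of $\Lambda$ by
\[
\Lambda^x=\prod_u\prod_{e\neq u(x)}\Lambda_{u,e},\qquad\Lambda_x=\bigcap_u\Lambda_{u,u(x)}.
\]
By the claim, they centralize each other. Let $K\leq\Lambda$ denote the constant maps. If $|\sigma|\leq d$, then $L^x_\sigma\leq\Lambda^x$, since $L^x_\sigma$ is generated by elements supported at single points of $S_\sigma$ other than $x_\sigma$. Thus $\Lambda^xK$ contains these $L_\sigma$. In particular it contains $f\cdot K$ for every monomial $f\in A_d$, so it is $A_d$-invariant and therefore equals $\Lambda$. It follows that $\Lambda^x$ is the full preimage of $L^x$. Proposition \ref{prop:coinvariants} with $m=1$ now says that
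\begin{equation}\label{eq:Pi}
\Pi=[\Pi,\Lambda^x]\qquad\text{for every }x\in S.
\end{equation}

Let $u_1,\dots,u_j$ be the coordinates. By \eqref{eq:Pi},
\[
\Pi\leq\gamma_j(\Lambda)=\prod_{x\in S}[\Lambda_{u_1,u_1(x)},\dots,\Lambda_{u_j,u_j(x)}]\leq\prod_{x\in S}\Lambda_x.
\]
If $\Pi\leq\prod_{y\in T}\Lambda_y$ for some $T\subseteq S$, and $x\in T$, then \eqref{eq:Pi} gives $\Pi\leq\prod_{y\in T\smallsetminus\{x\}}\Lambda_y$. Removing the points of $S$ one at a time, we obtain $\Pi=1$.
\end{proof}

\subsection{Higher degrees}

The first nonvanishing reduced homology group of a product of connected spaces is the sum of those of its factors. Bartholdi and Mikhailov \cite{BM} recently used this fact to raise finiteness degrees by means of commuting copies of a group. We apply it to the copies supported on parallel hyperplanes.

\begin{proposition}\label{prop:step}
Let $d\geq2n$ and $2\leq m\leq n-1$. If $\G_d$ is $(m-1)$-stable, then $\G_{d+p-1}$ is $m$-stable.
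\end{proposition}
\begin{proof}
Put $\N=\G_d$ and $\G=\G_{d+p-1}$. The quotient $\G/\N$ is $m$-stable by Lemma \ref{lem:poly}. Let $b\geq2d(n+1)$ be above the threshold of $\N$. By Lemma \ref{lem:extension}, it suffices to show that the natural map
\[
\iota\colon X_b(\N,\W)\to X_{pb+1}(\G,\W)
\]
is zero on $H_m$. Let $H$ be its image on $H_m$, which is a $\Z L$-module. For $x\in S$, let $I_x$ be the augmentation ideal of the factor $K$ of $L$ at $x$. We first show that
\begin{equation}\label{eq:IxIy}
I_xI_yH=0\qquad\text{for }x\neq y.
\end{equation}

Choose a coordinate $u\in W_i$ with $u(x)\neq u(y)$. Put $\epsilon=\{i\}$ if $i>0$, and $\epsilon=\emptyset$ if $i=0$. Let $W'$ be the span of the coordinates other than $u$. Decompose it by taking $W'_0=W'\cap W_\epsilon$, $W'_j=0$ for $j\in\epsilon$, and $W'_j=W_j$ for the remaining $j$. Each hyperplane $\{u=e\}$ is a copy of $S(W')$. This identifies the direct product $\prod_{e\in k}\N(W')$ with the subgroup $L\rtimes\sum_e\delta_eA_d(W')$ of $\G(W)$, and we have
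\[
\N(W_\sigma)\ \leq\ \prod_{e\in k}\N(W'_\sigma)\ \leq\ \G(W_{\sigma\cup\epsilon}).
\]
We obtain $L$-equivariant maps of posets
\[
X_b(\N,\W)\to\prod_{e\in k}X_b(\N,\W')\to X_{pb+1}(\G,\W).
\]
On index sets the first is $\sigma\mapsto(\sigma)_e$ and the second is $(\sigma_e)_e\mapsto\epsilon\cup\bigcup_e\sigma_e$; both send a coset to the coset containing it. The composite is pointwise greater than or equal to $\iota$, so it is homotopic to $\iota$. The factors of the middle term are $(m-1)$-connected. Hence its $H_m$ is the direct sum of the groups $H_m$ of the factors. The ideal $I_x$ annihilates every summand except the one indexed by $u(x)$, and similarly for $I_y$. This proves \eqref{eq:IxIy}.

By Proposition \ref{prop:coinvariants}, we have $H=\sum_{y\neq x}I_yH$ for every $x\in S$. Together with \eqref{eq:IxIy}, this gives $I_xH=0$ for every $x$. The same equality then gives $H=0$.
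\end{proof}

Theorem \ref{thm:stable} follows from Propositions \ref{prop:simply} and \ref{prop:step} by induction on $m$.

\section{The groups}\label{sec:groups}

It remains to find enough admissible pairs and to examine the resulting groups.

\subsection{Admissible overgroups}

We kill low-dimensional homology with the scalars of a large finite field, as in Quillen's work \cite{Q}.

\begin{proposition}\label{prop:admissible}
Let $B$ be a finite solvable group and let $p>\max(n,|B|^n)$ be prime. There is an admissible pair $(K,\alpha)$ with $K$ solvable and $B\leq K$.
\end{proposition}
\begin{proof}
For a prime $\ell$ dividing $|B|$, let $C_\ell\leq\FF_{\ell^p}^\times$ be the subgroup of order $(\ell^p-1)/(\ell-1)$. Let $\alpha$ act on it by $z\mapsto z^\ell$. Suppose that a prime $q$ divides $|C_\ell|$. If $\ell\equiv1\pmod q$, then $|C_\ell|\equiv p\pmod q$, so $p=q<\ell$, which is false. Hence $\ell$ has order $p$ modulo $q$, and $q>p$.

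Let $C$ be a finite direct product of such groups $C_\ell$, with repetitions allowed. For $q$ dividing $|C|$, the automorphism $\alpha$ acts on $H_j(C_\ell;\FF_q)$ by $\ell^{\lceil j/2\rceil}$. So for $1\leq j\leq n$, its eigenvalues on $H_j(C;\FF_q)$ are residues of integers between $2$ and $|B|^n<q$. Thus $(C,\alpha)$ is admissible.

We show by induction on the order that every quotient $B'$ of $B$ embeds in a finite solvable group $K$ with the following structure. The order of $K$ is prime to $p$, there is an automorphism $\alpha$ with $\alpha^p=1$, and there is an equivariant homomorphism from $K$ to a product $C$ as above that is an isomorphism on $H_j(-;\FF_q)$ for all $j\leq n$ and all primes $q$. Such a pair $(K,\alpha)$ is admissible.

The case $B'=1$ is clear. Otherwise let $M$ be a minimal normal subgroup of $B'$. It is an elementary abelian $\ell$-group for some $\ell$. Let $K_1$ be the group obtained for $B'/M$. By the Kaloujnine--Krasner theorem, $B'$ embeds in $M\wr(B'/M)\leq M^{K_1}\rtimes K_1$. Put
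\[
P=M^{K_1}\otimes_{\FF_\ell}\FF_{\ell^p},\qquad K=P\rtimes(K_1\times C_\ell),
\]
where $C_\ell$ acts by scalars. Then $K$ contains $B'$. The automorphism $\alpha$ of $K_1\times C_\ell$ extends to $K$: on $P$ it permutes the factors of $M^{K_1}$ through its action on $K_1$, and it acts on $\FF_{\ell^p}$ by Frobenius.

It remains to show that $K\to K_1\times C_\ell$ is an isomorphism on homology in degrees at most $n$. This is clear in characteristics other than $\ell$. In characteristic $\ell$, the Lyndon--Hochschild--Serre spectral sequence reduces it to showing that $C_\ell$, whose order is prime to $\ell$, has no invariants in $H_j(P;\overline{\FF}_\ell)$ for $1\leq j\leq n$. The characters of $C_\ell$ in $P\otimes_{\FF_\ell}\overline{\FF}_\ell$ have the form $z\mapsto z^{\ell^i}$. The homology of $P$ is built from exterior and divided powers of this space. So each character in degree $j$ is $z\mapsto z^w$, where $w$ is a nonempty sum of at most $j$ powers of $\ell$.

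If this character were trivial, then $(\ell-1)w$ would be a multiple of $\ell^p-1$ and a sum of at most $j(\ell-1)$ powers of $\ell$. But a nonempty sum of powers of $\ell$ that is divisible by $\ell^p-1$ has at least $p(\ell-1)$ terms. Indeed, reduce the exponents modulo $p$, and repeatedly replace $\ell$ equal terms by one term. This leaves a positive multiple of $\ell^p-1$ with at most $p$ digits in base $\ell$, so all $p$ digits equal $\ell-1$. Since $j\leq n<p$, the character is nontrivial.
\end{proof}

\subsection{Proofs of the main theorems}

Let $(K,\alpha)$ be admissible with $K$ solvable, and put $d=2n+(n-1)(p-1)$. By Theorems \ref{thm:stable} and \ref{thm:functor}, we can choose $R$ and $Q$ as in \S\ref{sec:divisors} so that all the groups
\[
\Gamma(U,s)=\G_d(U\otimes R^{\otimes s})\rtimes Q^s\qquad(\dim U<\infty,\ s\geq1)
\]
are of type $\F_n$. They are solvable, and their derived length exceeds that of $K$ by at most two.

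They are also residually finite. Each nonzero ideal $I$ of $R$ has finite index, and it gives a homomorphism from $\Gamma(U,s)$ to the virtually abelian group $\G_d(U\otimes(R/I)^{\otimes s})\rtimes Q^s$. Every finite-dimensional subspace of $R$ injects into some $R/I$, so these homomorphisms separate the elements of $\Gamma(U,s)$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $K\geq B$ from Proposition \ref{prop:admissible}, and let $\Gamma=\Gamma(k,1)$. It suffices to find a copy of $K$ in the kernel of any homomorphism $\varphi$ from $\Gamma$ to a finite group.

For a nonempty clopen set $O\subseteq S(R)$, let $\iota_O\colon K\to L(R)$ send $g$ to the map with value $g$ on $O$ and $1$ elsewhere. The Cantor set $S(R)$ contains infinitely many disjoint nonempty clopen sets. So there are $|K|$ of them for which the homomorphisms $\varphi\iota_O$ all equal the same $\psi$. Let $O'$ be their union. Then $\varphi\iota_{O'}(g)=\psi(g)^{|K|}=1$ for all $g\in K$, as required.

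The last assertion follows because finite solvable groups have unbounded Fitting length, and Fitting length does not increase on passing to a subgroup.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Choose primes $p>n$ and $q\equiv1\pmod p$. Let $K=\Z/q$, and let $\alpha$ be multiplication by an element $\zeta\in\FF_q^\times$ of order $p$. It acts on $H_j(K;\FF_q)$ by $\zeta^{\lceil j/2\rceil}$, so the pair is admissible. The group $\Gamma=\Gamma(k,1)$ is of type $\F_n$ and has derived length at most three.

Let $\Gamma_0\leq\Gamma$ have finite index, and let $j\geq1$. We show that $\gamma_j(\Gamma_0)$ is not nilpotent. Regard $R$ as the subgroup of linear functions in $A_d(R)$. Choose $0\neq f_0\in R\cap\Gamma_0$ and $1\neq z\in Q\cap\Gamma_0$. Then $f=(z-1)^jf_0$ is a nonzero element of $R$ that lies in $\gamma_j(\Gamma_0)$. It acts semisimply on the $\FF_q$-vector space $L(R)$. The subspace $[L(R),f]$ consists of the maps supported on $\{f\neq0\}$, so it is infinite. Since $L_0=L(R)\cap\Gamma_0$ has finite index in $L(R)$, the subspace $M=[L_0,f]$ is nonzero. It lies in $\gamma_j(\Gamma_0)$, and $[M,f]=M$ by semisimplicity. So $\gamma_j(\Gamma_0)$ is not nilpotent.

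Thus $\Gamma_0$ is not metanilpotent. In particular the derived length of $\Gamma$ is exactly three.
\end{proof}

The last proof uses a form of Shmel'kin's embedding \cite{Sh}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $z_1,\dots,z_s$ be a basis of $\Phi$, where we may assume $s\geq1$. Take $K\geq B$ from Proposition \ref{prop:admissible}. Choose a finite-dimensional $U$ with a surjective map of sets $(g_1,\dots,g_s)\colon S(U)\to B^s$. Put $W=U\otimes R^{\otimes s}$, and regard each $g_i$ as an element of $L(U)\leq L(W)$. Let $t_i\in Q^s$ be the element $t$ of the $i$th factor. Define a homomorphism
\[
\Phi\to\Gamma(U,s),\qquad z_i\mapsto g_it_i.
\]
Its kernel lies in $[\Phi,\Phi]$, which is the fundamental group of the standard Cayley graph of $\Z^s$.

A point $x\in S(W)$ labels the edge from $v$ to $v+e_i$ in this graph by $(t^vg_it^{-v})(x)\in B$. The subspaces $U\otimes t^v$ of $W$ are linearly independent, so every labelling of the edges by elements of $B$ arises in this way. The image of $w\in[\Phi,\Phi]$ is the element of $L(W)$ whose value at $x$ is the product of the labels along the loop $w$, with a label inverted when its edge is crossed backwards. Every homomorphism $[\Phi,\Phi]\to B$ comes from a labelling. Hence the kernel is exactly $V$.
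\end{proof}

\end{document}
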